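\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\al}{\alpha}
\newcommand{\ov}{\overline}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Failure of boundary partial regularity for stationary harmonic maps in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a harmonic map from the half space $\R^3_+$ into a closed smooth Riemannian manifold which is smooth in the interior, has finite energy and constant trace, and is discontinuous at every boundary point. Hence, in each dimension $n\ge3$, boundary monotonicity, small energy boundary regularity and boundary partial regularity all fail for stationary harmonic maps with smooth Dirichlet data.
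\end{abstract}

\section{Introduction}

In dimensions $n\ge3$, the regularity theory of harmonic maps rests on a monotonicity formula, which in turn comes from stationarity. Let $\Omega\subset\R^n$ be a smooth domain and let $(N,G)$ be a closed smooth Riemannian manifold. The stress tensor of $u\in H^1(\Omega,N)$ is $S_u=|\nabla u|^2I-2u^*G$.

\begin{definition}
A weakly harmonic map $u\in H^1(\Omega,N)$ is stationary if
\begin{equation}\label{stat}
\int_\Omega S_u:\nabla X=0\quad\hbox{for all } X\in C_c^\infty(\Omega,\R^n).
\end{equation}
\end{definition}

In particular, a finite energy harmonic map that is smooth in the open set $\Omega$ is stationary. Weakly harmonic maps are smooth when $n=2$ (H\'elein \cite{H}), and can be discontinuous everywhere when $n\ge3$ (Rivi\`ere \cite{R}). Evans \cite{E} and Bethuel \cite{B} proved that the interior singular set of a stationary harmonic map has zero $(n-2)$-dimensional measure. Jiang-Li-Yu \cite{JLY} recently showed that its dimension can equal $n-2$.

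Suppose now that $u$ has smooth Dirichlet data. Then $u$ is smooth near $\partial\Omega$ if it minimizes energy (Schoen-Uhlenbeck \cite{SU}) or if $n=2$ (Qing \cite{Q}). For $n=2$, Huang-Wang \cite{HW} also proved boundary oscillation estimates and the boundary energy identity for approximate harmonic maps, under both Dirichlet and weak anchoring conditions. For $n\ge3$, Wang \cite{W} extended Bethuel's theorem to the boundary, but had to {\it assume} a monotonicity inequality of the type
\begin{equation}\label{mono}
\rho^{2-n}\int_{B_\rho(x)\cap\Omega}|\nabla u|^2\le CR^{2-n}\int_{B_R(x)\cap\Omega}|\nabla u|^2+CR,
\qquad 0<\rho\le R\le R_0,
\end{equation}
at boundary points $x$. Scheven \cite{Sch} treated variationally harmonic maps, which are critical for a larger class of variations.

It has remained open whether stationarity alone implies \eqref{mono}, or any partial regularity at the boundary. Lin \cite{L} notes that boundary monotonicity is unknown, and for this reason states his boundary estimates for smooth maps. The corresponding hypothesis is also imposed in \cite{GLW,JZ}; see the discussion in \cite{M}. The closest counterexample we know is due to Poon \cite{P}. It has a single boundary singularity, and so is compatible with partial regularity.

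We answer both questions in the negative. Put $\R^3_+=\{x_3>0\}$.

\begin{theorem}\label{main}
Let $O$ be a nonempty open subset of $\partial\R^3_+$, possibly the whole plane, and let $2\le p<3$. There exist a torus $N$ with a smooth Riemannian metric and a harmonic map $u\in C^\infty(\R^3_+,N)$ with the following properties.
\begin{itemize}
\item[(i)] $\nabla u\in L^2\cap L^p(\R^3_+)$, $|\nabla u|\le C/x_3$, and the trace of $u$ on $\partial\R^3_+$ is constant.
\item[(ii)] $u$ is smooth up to the boundary away from $\ov O$, and has no limit at any point of $\ov O$.
\item[(iii)] There are no constants $C,R_0>0$ for which \eqref{mono} holds at all points of a nonempty open subset of $O$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For each $n\ge3$ there is a stationary harmonic map from the half ball $B_1^+\subset\R^n$ into a closed smooth manifold, which is smooth in the interior, has constant trace on the flat boundary, and is discontinuous at every point of the flat boundary. There is also a stationary harmonic map on a smooth bounded convex domain $\Omega\subset\R^3$ whose trace is smooth on all of $\partial\Omega$ and whose singular set contains a nonempty open subset of $\partial\Omega$.
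\end{corollary}

The map in Theorem \ref{main} is assembled from copies of the following one.

\begin{theorem}\label{single}
For every $d>0$ there exist a Cantor set $K\subset\partial\R^3_+$ of dimension less than $d$, a torus $N$ with a smooth metric, and a finite energy harmonic map $v\in C^\infty(\ov{\R^3_+}\setminus K,N)$, constant on $\partial\R^3_+\setminus K$, such that
\begin{equation}\label{density}
\inf_{x\in K}\ \liminf_{\rho\to0}\ \rho^{-1}\int_{B_\rho(x)\cap\R^3_+}|\nabla v|^2>0,
\end{equation}
and $v$ is discontinuous at each point of $K$.
\end{theorem}

We add three comments.

\smallskip
\noindent(1) The energy of $v(\cdot/\rho)$ tends to zero with $\rho$. Thus small energy does not imply boundary continuity, even for a fixed target and constant data.

\smallskip
\noindent(2) The range $p<3$ is optimal. If $\nabla u\in L^3$, the scaled energy of small balls is uniformly small. The interior small energy estimate and Poincar\'e's inequality on half balls then give continuity up to the boundary.

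\smallskip
\noindent(3) The target has large dimension, and its metric is part of the construction. We make no claim for round spheres, analytic metrics, or targets without harmonic two-spheres.

\smallskip
Our starting point is the boundary Rellich-Pohozaev argument of \cite[Lemmas 2.2 and 2.4]{HW}. There the equation is multiplied by $X\cdot\nabla u$ and integrated over a half ball, so that the flux of $S_u$ through the curved boundary is compared with the force on the flat boundary. If $u$ is smooth and constant on a piece of the flat boundary, that piece exerts a normal pressure and no tangential force. We use this balance law to build a solution. There are four steps.

First, we prescribe the stress. We hang a self-similar tree of strings above the boundary and hold up each vertex by the pressure of a harmonic function. The tangential force travels down the tree to a Cantor set, where it destroys monotonicity. Second, we construct a map $v$ into a Euclidean space whose values near the tree determine both the position and the address of the nearby vertex. Third, we choose a metric for which $v$ is harmonic. The main difficulty is that infinitely many pieces of the image accumulate on one another, while the metric must be smooth. For this reason every object has to depend smoothly on the address. Fourth, we add up small copies of $v$, which is possible because the metric is flat near the boundary value.

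Several ingredients are borrowed. The tree projects to the self-similar Steiner tree of \cite{PST,CT}. Jiang-Li-Yu \cite{JLY} correct a target metric by a tensor with prescribed stress divergence and a term that vanishes along the map; both devices appear in Lemma \ref{realize}. The remaining part of that lemma is in the spirit of Sullivan's work on taut foliations \cite{Su}, and our addresses imitate Smale's solenoid. Lemma \ref{runge} iterates the duality proof of the Runge property due to Lax and Malgrange \cite{Lax,Mal}. Inserting singularities of small energy on a dense set goes back to \cite{R}.

Section 2 contains the model stress tensor. Section 3 develops the linear theory on the tree. The map is constructed in section 4 and the metric in section 5, where Theorem \ref{single} is proved. Section 6 treats harmonic perturbations, and section 7 proves Theorem \ref{main} and Corollary \ref{cor}.

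\section{A balanced stress tensor on a self-similar tree}

Write $x=(x',x_3)\in\C\times\R$ and regard complex numbers as horizontal vectors. A prime denotes the horizontal part of a vector, and {\it odd} means odd in $x_3$. Euclidean metrics on targets are denoted by $g_0$, and $h(v)=v^*g_0$.

For a symmetric $2$-tensor $\gamma$ on $\R^L$, not necessarily positive, set
$$
\E(v,\gamma)_a=\partial_i\big(\gamma_{ab}(v)\partial_iv^b\big)-\tfrac12\partial_a\gamma_{bc}(v)\,\partial_iv^b\partial_iv^c .
$$
This is minus the first variation of $\frac12\int\tr v^*\gamma$. It is linear in $\gamma$, and $\E(v,g_0)=\Delta v$. If $\gamma$ is a metric, then $v$ is harmonic exactly when $\E(v,\gamma)=0$. For a symmetric $3\times3$ matrix $k$, put $S(k)=(\tr k)I-2k$. Differentiation gives the Rellich-Pohozaev identity
\begin{equation}\label{poh}
\Div S(v^*\gamma)=-2\,\E(v,\gamma)\cdot\nabla v .
\end{equation}
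The inverse $S^{-1}(T)=\frac12((\tr T)I-T)$ preserves nonnegativity.

The {\it load} $[F]$ of a compactly supported vector field $F$ is the functional $X\mapsto\int F\cdot X$ on the six-dimensional space of Killing fields of $\R^3$. It is determined by the force $\int F$ and the torque $\int x\times F$.

\begin{lemma}\label{bog}
Let $P$ be a closed ball. Between spaces of smooth fields supported in $P$ there are continuous linear operators $f\mapsto X$ and $F\mapsto k$, with $k$ symmetric, such that $\Div X=f$ whenever $\int f=0$, and $\Div S(k)=F$ whenever $[F]=0$.
\end{lemma}
\pf The first operator is Bogovski\u\i's; see \cite{CM}. The second follows by Belinfante's symmetrization. If $[F]=0$, write $F_i=\partial_jA_{ij}$. Since the torque vanishes, $\int(A_{ij}-A_{ji})=0$. Hence $\frac12(A_{ij}-A_{ji})=\partial_lb_{ijl}$ with $b_{ijl}=-b_{jil}$. The tensor $\frac12(A_{ij}+A_{ji})+\partial_l(b_{ilj}+b_{jli})$ is symmetric and has divergence $F$. Apply $S^{-1}$ to it. \qed

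The next map transmits pressure from the boundary to a ball.

\begin{lemma}\label{phi}
There is a smooth odd map $\phi:\R^3\to\R^8$ such that:
\begin{itemize}
\item[(i)] in $\R^3_+$, $\Delta\phi$ has compact support in $B_{1/4}(e_3)$;
\item[(ii)] $|\phi|\le C|x_3|(1+|x|)^{-3}$ and $|\nabla^l\phi|\le C_l(1+|x|)^{-2-l}$;
\item[(iii)] on $\R^3_+$, $\phi$ is a nowhere vanishing injective immersion;
\item[(iv)] the restriction $F^0$ of $\Div S(h(\phi))$ to $\R^3_+$ has force $e_3$ and torque $0$.
\end{itemize}
\end{lemma}
\pf The inversion $\iota(x)=-e_3+2(x+e_3)/|x+e_3|^2$ maps $\R^3_+$ onto the unit ball and $e_3$ to $0$. By the Kelvin transform,
$$\phi^0=|x+e_3|^{-1}\big(|\iota|^{-1}-1,\ (|\iota|^{-3}-1)\iota\big)$$
is harmonic in $\R^3_+\setminus\{e_3\}$. It vanishes on the boundary and at infinity, and its first component is positive. Dividing the other components by the first gives $(1+|\iota|^{-1}+|\iota|^{-2})\iota$. This is an injective immersion, because $\rho+1+\rho^{-1}$ has negative derivative on $(0,1)$.

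Take $\psi_1,\psi_2\in C_c^\infty(B_{1/4}(e_3))$, nonnegative and radial about $e_3$, with $\psi_1=1$ near $e_3$ and $\psi_2>0$ on $\supp\psi_1$. Let $\phi$ be the odd extension of $((1-\psi_1)\phi^0,\psi_2,\psi_2x)$. Then (i) and (iii) hold. Since $\phi$ is the Newtonian potential of an odd function with compact support, (ii) holds. The tensor $h(\phi)$ is invariant under the group $O(2)$ acting on $x'$, so the torque vanishes. The divergence theorem gives $\int F^0=e_3\int_{\{x_3=0\}}|\partial_3\phi|^2$, which is nonzero by Hopf's lemma. Multiplying $\phi$ by a constant gives (iv). \qed

We now define the tree. Its vertices are the empty word $\emptyset$, called the root, and the words $\al=j_1\cdots j_k$ with $j_1\in\{-1,1,3\}$ and $j_i\in\{-1,1\}$ for $i\ge2$. We write $|\al|=k$ for the level, $\al^-$ for the parent, and $d(\al,\beta)$ for the graph distance. Sums over $j$ run over the children $\al j$ of the vertex in question. Put $m_\emptyset=3$, and $m_\al=1$ otherwise.

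Let $\omega=e^{i\pi/3}$ and $r=4^{-m_0}$, where $m_0\ge4$ is an integer. Set
$$\sigma_j(y)=(\omega^j(1+ry'),\,ry_3),\qquad \sigma_\al=\sigma_{j_1}\circ\cdots\circ\sigma_{j_k}.$$
Then $\sigma_\al(y)=\zeta_\al+\ell_\al R_\al y$. Here $\ell_\al=r^{|\al|}$, $R_\al$ is the rotation of $y'$ by a sixth root of unity $\omega_\al$, and
$$\omega_{\al j}=\omega_\al\omega^j,\qquad \zeta_{\al j}=\zeta_\al+\ell_\al\omega_{\al j}.$$
The set $K=\bigcap_k\bigcup_{|\al|=k}\sigma_\al(\ov B_2)$ is a Cantor set in $\partial\R^3_+$ of dimension $\log2/\log(1/r)$.

For a tensor $k$, a force field $F$, and the right hand side $e$ of a second order equation, we put
$$\sigma_{\al\#}k=(\sigma_\al^{-1})^*k,\qquad
\sigma_{\al\#}F=\ell_\al^{-3}R_\al F\circ\sigma_\al^{-1},\qquad
\sigma_{\al\#}e=\ell_\al^{-2}e\circ\sigma_\al^{-1}.$$
Thus $\Div S$ commutes with $\sigma_{\al\#}$, and $\E(v\circ\sigma_\al^{-1},\gamma)=\sigma_{\al\#}\E(v,\gamma)$. The {\it sum} of a family $(k_\al)$ of such objects means $\sum_\al\sigma_{\al\#}k_\al$.

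\begin{lemma}\label{model}
There exist $s\in(0,\frac1{10})$ and symmetric tensors $H_\al\in C_c^\infty(\R^3_+)$, the same for all $\al\ne\emptyset$, with the following property. Let $H$ be their sum, and put
$$\varphi(y)=\sqrt{(1-r)s}\,\phi(y/s),\qquad \varphi_\al=\sqrt{m_\al}\,\varphi\circ\sigma_\al^{-1}.$$
Then, in $\R^3_+$,
\begin{equation}\label{ideal}
H_\al+\frac{m_\al}2h(\varphi)\ge0,\qquad \Div S(H)+\sum_\al\Div S(h(\varphi_\al))=0 .
\end{equation}
\end{lemma}
\pf Let $\psi\ge0$ be smooth and radial about $e_3$, with $\int\psi=1$ and $\{\psi>0\}=B_{1/2}(e_3)$. Approximate it in $C^\infty$ by a function $\tilde\psi$, also radial and of integral one, supported in a smaller closed concentric ball $Q\supset B_{1/4}(e_3)$. The fields $\tilde\psi(y)y-F^0$ and $(\psi-\tilde\psi)(y)y$ have zero load. Apply Lemma \ref{bog} to the first in $Q$ and to the second in $\ov B_{1/2}(e_3)$. The second solution is as small as we please, and $h(\phi)$ is positive definite on $\ov B_{1/2}(e_3)$. So the sum $k$ of the two solutions can be made to satisfy
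$$\Div S(k+h(\phi))=\psi(y)y,\qquad k+\tfrac12h(\phi)\ge0\ \hbox{ outside }Q.$$
With $k_s=(1-r)s^{-1}k(\cdot/s)$ and $\psi_s=s^{-3}\psi(\cdot/s)$, this gives
\begin{equation}\label{up}
\Div S(k_s+h(\varphi))=(1-r)\psi_s(y)\,y .
\end{equation}

Next put $d_j(y)=\omega^j-(1-r)y$ and $b_t=1-(1-r)t$, and define
$$
S^j(x)=\int_0^1b_t^{-3}\,(\psi_s\,d_j\otimes d_j)\Big(\frac{x-t\omega^j}{b_t}\Big)\,dt .
$$
This is a smooth nonnegative tensor with compact support in $\R^3_+$. It superposes strings stretched from $y$ to $y+d_j(y)=\omega^j+ry$. Indeed,
$$\int S^j:\nabla X=\int\psi_s(y)\,d_j(y)\cdot\big(X(y+d_j(y))-X(y)\big)\,dy .$$
Since $d_j(R_jy)=R_jd_0(y)$, it follows that $\Div S^j=\psi_sd_j-\sigma_{j\#}(\psi_sd_0)$. Set
$$H_\al=m_\al k_s+\sum_jS^{-1}(S^j).$$
Because $\omega+\omega^{-1}=1$ and $\omega^3=-1$, we have
$$d_1+d_{-1}-d_0=-(1-r)y,\qquad d_1+d_{-1}+d_3=-3(1-r)y .$$
Together with \eqref{up}, these identities prove the equation in \eqref{ideal}.

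The inequality is clear outside $sQ$. For $\xi\in Q$, the part $0\le t\le s$ of the integral defining $s^2S^j(s\xi)$ converges uniformly, as $s\to0$, to
$$\omega^j\otimes\omega^j\int_0^1\psi(\xi-\tau\omega^j)\,d\tau .$$
The last integral has a positive lower bound on $Q$. Moreover, $S^{-1}(\omega^j\otimes\omega^j)$ is nonnegative with kernel $\R\omega^j$. Using $j=1$ and $j=-1$, we get $\sum_jS^{-1}(S^j)\ge c\,s^{-2}I$ on $sQ$ for some $c>0$. As $k_s=O(s^{-1})$, the inequality holds for small $s$. \qed

\section{Some lemmas for families indexed by the tree}

Put $B=B_{s/4}(se_3)$, $B^*=\ov B_{s/2}(se_3)$ and $A=\{2\le|y|\le3\}$. Fix a radial cutoff $0\le\eta\le1$ with $\eta=1$ on $B_2$ and $\eta=0$ outside $B_3$. Set
$$\eta_\emptyset=1,\qquad \eta_\al=\eta\circ\sigma_\al^{-1}\quad(\al\ne\emptyset),\qquad \theta_\al=\eta_\al-\sum_j\eta_{\al j}.$$
The $\theta_\al$ form a locally finite partition of unity on $\R^3\setminus K$, and only supports of adjacent vertices meet. The shells $\sigma_\al A$ are pairwise disjoint and avoid all the balls $\sigma_\beta B^*$. On $\sigma_\beta B^*$ we have $\theta_\beta=1$.

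Fix $\lambda\in C_c^\infty(\R)$ with $\lambda(\varrho)=\varrho^{m_0}$ for $|\varrho|\le\frac14$ and $\lambda(1)=1$. We can take its $C^2$ norm bounded independently of $m_0$. For an integer $M\ge1$, let
$$W=\big\{w=(z,\varpi,q):\ z=(t,\varrho,\zeta)\in\R\times\R\times\C,\ \ \varpi^6=1,\ \ q\in\mathbb Z/M\mathbb Z\big\},$$
and define diffeomorphisms of $W$ by
$$T_j(t,\varrho,\zeta,\varpi,q)=\big(j+\tfrac t4,\ \tfrac\varrho4,\ \zeta+\lambda(\varrho)\varpi\omega^j,\ \varpi\omega^j,\ q+1\big).$$
The {\it address} of a vertex is defined by $w_\emptyset=(0,1,0,1,0)$ and $w_{\al j}=T_jw_\al$. Thus
$$w_\al=(z_\al,\omega_\al,|\al|),\qquad z_\al=(t_\al,4^{-|\al|},\zeta_\al),\qquad |t_\al|\le3,\quad |z_\al|\le4 .$$
The derivatives of any fixed positive order of all compositions of the $T_j$ are uniformly bounded. {\it No constant in this section depends on $M$.}

\begin{definition}
A family $f=(f_\al)$ of vector valued functions on $\R^3$ is tame if $f_\al=\hat f(\cdot,w_\al)$, where $\hat f$ is smooth on $\R^3\times W$ and bounded together with each of its derivatives. We call $\hat f$ the symbol, and set
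$$\|f\|_{k,l}=\max_{i\le k,\ i'\le l}\ \sup|\nabla_z^i\nabla_y^{i'}\hat f|.$$
The family is supported in $P$ if $\hat f(y,w)=0$ for $y\notin P$.
\end{definition}

A tame family always comes with a chosen symbol, and our operations act on symbols. Continuity refers to the norms above. Families of constants are allowed. Tameness is preserved by products, by derivatives and by composition with smooth functions. We need three further facts.

\smallskip
\noindent(T1) {\it Moves.} The indicators of the root and of level one have as symbols bump functions of $\varrho$ near $1$ and near $\frac14$. The downward move $f\mapsto(f_{\al j})_\al$ has symbol $\hat f\circ T_j$, multiplied by the symbol of the root if $j=3$. The upward move gives $f_{\al^-}$ if $\al$ ends with $j$, and $0$ otherwise. Its symbol is $\kappa(t-j)\,\hat f\circ T_j^{-1}$, where $\kappa\in C_c^\infty((-1,1))$ equals $1$ on $[-\frac34,\frac34]$. Moves are bounded in each $\|\cdot\|_{k,l}$. For $k=2$ the bound is an absolute constant, independent of $r$.

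The shortest path from $\al$ to $\beta$ erases some letters and then appends some. We call this list of steps its {\it route} $\pi$. There are at most $6^k$ routes of length $|\pi|=k$, and $\sigma_\pi=\sigma_\beta^{-1}\sigma_\al$ depends only on $\pi$. We put $(\pi f)_\al=f_\beta$ if $\pi$ leads from $\al$ to $\beta$, and $(\pi f)_\al=0$ if $\pi$ cannot be followed from $\al$. This operation is a composition of $|\pi|$ moves.

\smallskip
\noindent(T2) {\it Gathering.} Let $Q$ be $A$ or a compact subset of $\R^3_+$. Then $\sigma_\al Q$ meets $\supp\theta_\beta$ only if $d(\al,\beta)\le C(Q)$. This is clear for $A$. In the other case, $|\beta|-|\al|$ is bounded above because $x_3\le3\ell_\beta$ on $\supp\theta_\beta$ for $\beta\ne\emptyset$. Also, $\eta_{\al'}=1$ near $\sigma_\al Q$ for an ancestor $\al'$ at bounded distance from $\al$, so $\beta$ descends from $\al'$.

Consequently, suppose that $(f_\beta)$ is tame and that $f_\beta\circ\sigma_\beta^{-1}$ is supported in $\supp(\theta_\beta+\theta_{\beta^-})$, the second term being omitted at the root. Then, on $Q$,
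$$\Big(\sum_\beta f_\beta\circ\sigma_\beta^{-1}\Big)\circ\sigma_\al=\sum_{|\pi|\le C(Q)+1}(\pi f)_\al\circ\sigma_\pi .$$
The right side is tame, with norms at most $C_{k,l}(Q)\|f\|_{k,l}$.

\smallskip
\noindent(T3) {\it Symmetry.} Call an operation {\it local} if it is built, by finite sums and compositions, from moves, the indicators in (T1), and fixed continuous linear operators in the variable $y$. The $T_j$ preserve the slice $\{\varrho=0\}$ and commute there with the rotation $\varpi\mapsto\omega\varpi$. Hence local operations, and their limits, act on restrictions of symbols to this slice and commute there with this rotation.

\smallskip
The first lemma finds the flux along the edges when the forces at the vertices are given.

\begin{lemma}\label{flux}
Let $(f_\al)$ be a tame family of numbers whose symbol is independent of $\varpi$ on $\{\varrho=0\}$. There is a tame family $(\Phi_\al)$, depending linearly and continuously on $f$, such that
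$$\Phi_\al-\sum_j\Phi_{\al j}=f_\al\quad(\al\neq\emptyset),\qquad \sup_\al|\Phi_\al|\le C\|f\|_{2,0}.$$
\end{lemma}
\pf We work on $\{|t|\le5,\ |\varrho|\le2\}$, which $T_{\pm1}$ map into itself, and cut off at the end. Let $\mathcal Lg=g\circ T_1+g\circ T_{-1}$. For functions of $(t,\zeta,q)$, put
$$\mathcal L_0g=\sum_\pm g(\pm1+t/4,\zeta,q+1).$$
Let $f_0=\hat f|_{\varrho=0}$. Since $\sup|\partial_t\mathcal L_0g|\le\frac12\sup|\partial_tg|$, the series
$$\Phi^1=\sum_{k\ge0}\big(\mathcal L_0^kf_0-\mathcal L_0^kf_0|_{t=0}\big)$$
converges with all derivatives, and $g=f_0-(I-\mathcal L_0)\Phi^1$ is independent of $t$. The function $\Phi^2=-\sum_{k\ge1}2^{-k}g(\zeta,q-k)$ solves $(I-\mathcal L_0)\Phi^2=g$. Hence $\hat f-(I-\mathcal L)(\Phi^1+\Phi^2)$ vanishes for $\varrho=0$. It can therefore be written as $\varrho\tilde f$, with $\tilde f$ smooth and $\sup|\tilde f|\le C\|f\|_{2,0}$. The series
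$$\Phi^3=\sum_{k\ge0}\mathcal L^k(\varrho\tilde f)=\varrho\sum_{k\ge0}4^{-k}\mathcal L^k\tilde f$$
also converges with all derivatives. The required symbol is $\Phi^1+\Phi^2+\Phi^3$. \qed

Once a flux is known, the torques and the root cause no obstruction.

\begin{lemma}\label{balance}
Let $P\subset\R^3_+$ be a closed ball containing $B$ and the three balls $\sigma_jB$. Let $(F_\al)$ be a tame family of vector fields supported in $P$, with sum $F$. Suppose that a tame family of vectors $(\Phi_\al)$ satisfies
\begin{equation}\label{kirch}
\Phi_\al-\sum_j\Phi_{\al j}=R_\al\int F_\al\qquad(\al\ne\emptyset).
\end{equation}
Then there is a tame family of symmetric tensors $(k_\al)$, supported in $P$, whose sum $k$ solves $\Div S(k)=F$ in $\R^3_+$. It depends linearly and continuously on the two given families, and for some $l$,
\begin{equation}\label{kbound}
\sup_\al\|k_\al\|_{C^0}\le C\sup_\al\big(\|F_\al\|_{C^l}+|\Phi_\al|\big).
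\end{equation}
\end{lemma}
\pf Since $2r<1$, the Neumann series $\sum_k r^k\mathcal L^k$ gives a tame solution of
$$\Gamma_\al=R_\al\int y\times F_\al+\sum_j\big(\omega_{\al j}\times\Phi_{\al j}+r\Gamma_{\al j}\big)\qquad(\al\ne\emptyset).$$
Let $\Lambda_\al$ be the load with force $\Phi_\al$ and with torque $\ell_\al\Gamma_\al$ about $\zeta_\al$. Then
\begin{equation}\label{loads}
\Lambda_\al=[\sigma_{\al\#}F_\al]+\sum_j\Lambda_{\al j}
\end{equation}
for $\al\ne\emptyset$. We define $\Lambda_\emptyset$ by the same formula.

We can arrange that $\Lambda_\emptyset=0$. Given $b_i\in\R^3$ for $i\in\{-1,1,3\}$, add ${\rm Re}(\omega_\al\omega^{-i})\,b_i$ to $\Phi_\al$ whenever the first letter of $\al$ is $i$. The change is tame, because these vertices are characterized by $|\zeta_\al-\omega^i|\le2r$. It preserves \eqref{kirch}, because $\omega+\omega^{-1}=1$. It changes $\Lambda_\emptyset$ by the loads of the forces $b_i$ applied at the points
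$$\omega^i+\sum_\beta\ell_{\beta^-}{\rm Re}(\omega_\beta\omega^{-i})\,\omega_\beta ,$$
where $\beta$ runs over the proper descendants of the vertex $i$. The sum has modulus at most $\sum_{k\ge1}(2r)^k<\frac1{100}$, so the three points are not collinear. A Killing field that vanishes at three such points is zero. Hence these forces span all loads, and a fixed linear choice of the $b_i$ makes $\Lambda_\emptyset=0$.

Fix a linear right inverse of the load map on $C_c^\infty(B,\R^3)$. It gives a tame family $(E_\al)$ supported in $B$, with $[\sigma_{\al\#}E_\al]=\Lambda_\al$ and $E_\emptyset=0$. By \eqref{loads}, each field $F_\al-E_\al+\sum_j\sigma_{j\#}E_{\al j}$ has zero load. These fields form a tame family supported in $P$. Their sum is locally finite in $\R^3_+$ and telescopes to $F$. Now apply Lemma \ref{bog}. Each step is bounded in the supremum over $\al$, which gives \eqref{kbound}. \qed

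Sums of Newtonian potentials decay only exponentially along the tree, which is not enough for tameness. We obtain faster decay by allowing free sources in the balls $\sigma_\al B$.

\begin{lemma}\label{runge}
Let $(e_\al)$ be a tame family with odd symbol, supported in $A$, with $e_\emptyset=0$ and sum $e$. There is a tame odd family $(f_\al)$, with supports as in {\rm(T2)}, such that $f=\sum_\al f_\al\circ\sigma_\al^{-1}$ tends to zero at infinity and
$$\Delta f=e\quad\hbox{in }\R^3_+\setminus\bigcup_\al\sigma_\al\ov B,\qquad \|(f_\al)\|_{k,l}\le C_{k,l}\|(e_\al)\|_{k,l}.$$
The solution operator is a limit of local operations.
\end{lemma}
\pf Fix $\al\ne\emptyset$ and put $\chi=(\theta_\al+\theta_{\al^-})\circ\sigma_\al$. This function equals $1$ on $A$, on $B$ and on the mirror image $B'$ of $B$. Its gradient is supported in the shells $\sigma_\al^{-1}\sigma_\beta A$, where $\beta\neq\emptyset$ is a child, a sibling or the parent of $\al$. Let $U$ be the union of the corresponding larger shells $\sigma_\al^{-1}\sigma_\beta\{\frac32<|y|<4\}$. The sets $A$, $B$ and $B'$ lie in one component of $\R^3\setminus\ov U$. The whole configuration depends only on the last letter of $\al$ and on whether $|\al|=1$.

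Let $\mathcal N$ be the Newtonian potential, normalized by $\Delta\mathcal N=I$. Let $\mathcal V\subset L^2_{\rm odd}(U)$ consist of the restrictions of $\mathcal Nb$, for odd $b\in C_c^\infty(B\cup B')$. If $\mu\in L^2_{\rm odd}(U)$ is orthogonal to $\mathcal V$, then $\mathcal N\mu=0$ on $B$, and hence on $A$ by unique continuation. Therefore the compact operator $\mathcal N:L^2_{\rm odd}(A)\to L^2_{\rm odd}(U)$ has range in $\ov{\mathcal V}$. Projecting onto a large finite dimensional subspace of $\mathcal V$, we find for each $\epsilon>0$ a bounded finite rank operator $b_\epsilon$, with odd values in $C_c^\infty(B\cup B')$, such that
$$\|\mathcal N(g+b_\epsilon g)\|_{L^2(U)}\le\epsilon\|g\|_{L^2(A)}.$$
Put $\mathcal Q_\epsilon g=\chi\,\mathcal N(g+b_\epsilon g)$. Then $\Delta\mathcal Q_\epsilon g=g+b_\epsilon g-\mathcal D_\epsilon g$, where $\mathcal D_\epsilon g$ is supported in the neighboring shells. Interior estimates for harmonic functions give $\|\mathcal D_\epsilon g\|_{C^l}\le C_l\,\epsilon\|g\|_{L^2}$.

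Do this at every $\al\neq\emptyset$, and assign each piece of the error to the vertex in whose shell it lies. We obtain local operations $\mathcal Q_\epsilon$ and $\mathcal D_\epsilon$ on tame families. Their norms with respect to $\|\cdot\|_{k,l}$ are at most $C(\epsilon,k,l)$ and $C_{k,l}\,\epsilon$. By a diagonal choice, let $\epsilon_i\to0$ so slowly that $C(\epsilon_i,k,l)=O(i)$ for every fixed $k$ and $l$. Then
$$\sum_{i\ge0}\mathcal Q_{\epsilon_i}\mathcal D_{\epsilon_{i-1}}\cdots\mathcal D_{\epsilon_0}$$
converges in every norm, since its $i$-th term has norm $O(i\,C_{k,l}^{\,i}\,\epsilon_0\cdots\epsilon_{i-1})$. Apply this operator to $(e_\al)$. The equation follows by telescoping, and the limit at infinity follows from uniform convergence. \qed

\section{Construction of the map}

Fix closed balls $P_0,P_1\subset\R^3_+$ with $P_0\subset{\rm int}\,P_1$, such that ${\rm int}\,P_0$ contains $B^*$, the balls $\sigma_j\ov B$, and the supports of the $H_\al$. Choose $a>0$ with $|\varphi|\ge3a$ on $P_1$. By Lemma \ref{phi}(ii), there is a closed ball $P_2\subset\R^3_+$ whose interior contains $\{y\in\R^3_+:|\varphi(y)|\ge a/4\}$. These choices depend on $r$, but not on $M$.

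A {\it color} $c$ consists of a string of at most $M$ letters, a sixth root of unity $\varpi_c$, and a residue $q_c$ modulo $M$. We write $\al\in c$, or $c=c(\al)$, if the string consists of the last $\min(M,|\al|)$ letters of $\al$, $\omega_\al=\varpi_c$, and $|\al|\equiv q_c$. Colors that contain no vertex are kept for the sake of symmetry. The following facts are immediate. The root is alone in its color. The color of $\al j$ is determined by $c(\al)$ and $j$. Distinct vertices of one color are at distance at least $M$. By (T1), the indicator of a color is tame.

\begin{theorem}\label{map}
If $r$ is sufficiently small, there exist $M$ and a smooth, bounded, odd map
$$v=(v^c)_c:\R^3\setminus K\to\R^L=\bigoplus_c\R^{40}$$
with the following properties, where $v_\al=v\circ\sigma_\al$.
\begin{itemize}
\item[(a)] $\Delta v=0$ in $\R^3_+\setminus\bigcup_\al\sigma_\al\ov B$, $v\to0$ at infinity, and $|\nabla v|\le C\ell_\al^{-1}$ on $\supp\theta_\al$.
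\item[(b)] Near $P_2$, the family $(v_\al)$ agrees with a tame family.
\item[(c)] For each color $c$, the balls $\sigma_\al P_2$, $\al\in c$, are disjoint. We have $|v^c|\le a$ in $\R^3_+$ outside these balls, and $|v^c|\ge2a$ on $\sigma_\al P_1$ for $\al\in c$. There is a smooth map $(Y_c,Z_c):\R^L\to\R^3\times\R^4$ such that
\begin{equation}\label{decode}
(Y_c,Z_c)(v_\al(y))=(y,z_\al)\qquad(y\in P_2,\ \al\in c).
\end{equation}
\item[(d)] There is a tame family of symmetric tensors, supported in $P_0$, whose sum $\tilde H$ satisfies, for some $c_0>0$ and all $\al$,
$$\Div S(h(v)+\tilde H)=0\ \hbox{ in }\R^3_+,\qquad h(v)+\tilde H\ge c_0\ell_\al^{-2}I\ \hbox{ on }\sigma_\al P_0 .$$
\end{itemize}
\end{theorem}
\pf Take $M=2J+2$ with $J$ large. In this proof, $C_*$ is an absolute constant. The constants $C$ and $C_l$ in the estimates of Steps 1--4 may depend on $r$, but not on $J$.

\smallskip
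\noindent{\it Step 1. Definition of $v$.} Put $\nu(z)=(1,z)/\sqrt{1+|z|^2}\in\R^5$ and $\chi_\beta=\sum_{d(\al,\beta)\le J}\theta_\al$. Define
$$V^c=\sum_{\beta\in c}\chi_\beta\,\varphi_\beta\otimes\nu(z_\beta).$$
The terms have disjoint supports and $|\nu|=1$, so
\begin{equation}\label{orth}
\sum_ch(V^c)=\sum_\beta h(\chi_\beta\varphi_\beta).
\end{equation}
Let $\nu^c_\al=\sqrt{m_\al}\,\nu(z_\al)$ for $\al\in c$, and $\nu_\al^c=0$ otherwise. Its symbol is the product of $\nu(z)$, the indicator of $(\varpi,q)=(\varpi_c,q_c)$, and a function of $(t,\varrho)$. The last factor depends only on the string of $c$, and is obtained by at most $M$ upward moves from a constant or from a multiple of the symbol of the root. We have
\begin{equation}\label{Vloc}
(\theta_\al V^c)\circ\sigma_\al=(\theta_\al\circ\sigma_\al)\sum_{|\pi|\le J}(\varphi\circ\sigma_\pi)\otimes(\pi\nu^c)_\al .
\end{equation}

We claim that
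\begin{equation}\label{decay}
\|\varphi\circ\sigma_\pi\|_{C^l(A\cup B^*)}\le C_l\,r^{|\pi|}.
\end{equation}
Suppose that $\pi$ leads from $\al$ up $i$ steps to $\al'$, and then down $k$ steps to $\beta$. The similarity $\sigma_\pi$ has ratio $r^{i-k}$. If $k\ge1$ and $y\in A\cup B^*$, then $|\sigma_\al y-\zeta_\beta|\ge\ell_{\al'}/2$. So in all cases $1+|\sigma_\pi y|\ge r^{-k}/2$. Lemma \ref{phi}(ii) now bounds the function by $Cr^{i+2k}$, and its derivatives of order $l\ge1$ by $C_lr^{il+2k}$. This proves \eqref{decay}.

Outside the balls $\sigma_\al\ov B$, the Laplacian of $V^c$ in $\R^3_+$ comes from the cutoffs. On the shell $\sigma_\al A$, $\al\neq\emptyset$, the function $\chi_\beta$ is constant except in two cases. It equals $\eta_\al$ if the route from $\al$ to $\beta$ is downward of length $J$. It equals $1-\eta_\al$ if the route starts upward and has length $J+1$. Hence this part of $\Delta V^c$ is the sum of the tame family
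$$e^c_\al=\sum_\pi\pm\big(2\nabla\eta\cdot\nabla(\varphi\circ\sigma_\pi)+(\Delta\eta)\,\varphi\circ\sigma_\pi\big)\otimes(\pi\nu^c)_\al\qquad(\al\ne\emptyset),$$
where $\pi$ runs over those routes. Let $f^c$ be given by Lemma \ref{runge}, and set
$$v^c=V^c-f^c .$$
For each $J$, properties (a) and (b) follow from \eqref{Vloc}, Lemma \ref{runge} and (T2).

By (T1) and \eqref{decay}, we can choose the absolute constant $C_*\ge6$ so that there are at most $C_*^J$ colors, the sum in \eqref{Vloc} has $\|\cdot\|_{2,l}$ norm at most $C_lC_*^J$ over $A\cup B^*$, and
\begin{equation}\label{fsmall}
\|(f^c_\al)\|_{2,l}\le C_l\|(e^c_\al)\|_{2,l}\le C_l(C_*r)^J .
\end{equation}
We require $C_*^3r<1$. Then $\epsilon_J=(C_*^3r)^J$ tends to zero as $J\to\infty$.

\smallskip
\noindent{\it Step 2. Proof of {\rm(c)}.} For large $J$, (T2) shows that $\chi_\al=1$ near $\sigma_\al P_2$. This gives the disjointness. The two bounds for $|v^c|$ follow from the choice of $a$ and $P_2$, since $\sup|f^c|\le C\epsilon_J$. For $\al\in c$ and $y\in P_2$, the value $v^c_\al(y)$ is obtained by evaluating at $(y,z_\al)$ a map of the form
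$$(y,z)\mapsto\sqrt{m_\al}\,\varphi(y)\otimes\nu(z)+O_{C^1}(\epsilon_J),$$
which depends only on $c$. Here we used \eqref{fsmall} and (T2). By Lemma \ref{phi}(iii), the main term embeds the compact convex set $P_2\times\{|z|\le5\}$. For large $J$, so does the perturbed map. Extend its inverse smoothly to $\R^{40}$ and compose with the projection $\xi\mapsto\xi^c$. This gives \eqref{decode}.

\smallskip
\noindent{\it Step 3. The unbalanced forces.} By \eqref{poh} and \eqref{ideal}, $\Div S(h(v)+H)$ is the sum of a family $(F_\al)$ of fields that vanish outside $\ov B$. On $\sigma_\al B^*$ we have $\sum_c\Delta V^c\cdot\nabla V^c=\Delta\varphi_\al\cdot\nabla\varphi_\al$. Therefore, on that ball,
$$\sigma_{\al\#}F_\al=2\sum_c\big(\Delta V^c\cdot\nabla f^c+\Delta f^c\cdot\nabla V^c-\Delta f^c\cdot\nabla f^c\big).$$
We define the symbol of $(F_\al)$ by this formula, using \eqref{Vloc} and (T2), and multiply it by a fixed cutoff which is supported in $B^*$ and equals $1$ on $\ov B$. Step 1 gives
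$$\|(F_\al)\|_{2,l}\le C_l\epsilon_J .$$

We next find a small solution of \eqref{kirch}. The rotation $\varpi\mapsto\omega\varpi$ permutes the symbols of the $\nu^c$. By (T3), on $\{\varrho=0\}$ it permutes the terms in the sum over $c$. Thus the symbol of $\int F_\al\cdot e_3$ is independent of $\varpi$ on that slice. Lemma \ref{flux} then gives the vertical component of $\Phi_\al$, of size at most $C\epsilon_J$.

The horizontal components come from the boundary Rellich identity. Put
$$\Phi_\al'=-\int_{\R^3_+}\big(S(h(v))\nabla\eta_\al\big)' .$$
This family is tame by (T2). Since $v$ vanishes on $\partial\R^3_+\setminus K$, so does $(S(h(v))e_3)'$. Integration by parts therefore produces no boundary term, and for $\al\ne\emptyset$,
$$\Phi'_\al-\sum_j\Phi'_{\al j}=\int_{\R^3_+}\theta_\al\big(\Div S(h(v))\big)'=\Big(R_\al\int F_\al\Big)'.$$
In the last equality we used that $\Div S(h(\varphi_\al))$ has no horizontal force. The same integration by parts gives $\int_{\R^3_+}(S(h(\varphi_\beta))\nabla\eta_\al)'=0$ for every $\beta$, because $\eta_\al$ is constant on $\sigma_\beta B$. Moreover, \eqref{orth}, \eqref{decay} and \eqref{fsmall} give
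$$\Big|h(v)-\sum_{d(\al,\beta)<J}h(\varphi_\beta)\Big|\le C\epsilon_J\ell_\al^{-2}\quad\hbox{on }\sigma_\al A .$$
Hence $|\Phi_\al'|\le C\epsilon_J$.

\smallskip
\noindent{\it Step 4. Proof of {\rm(d)}.} Apply Lemma \ref{balance} with $P=P_0$, and put $\tilde H=H-k$. The equation in (d) holds. By \eqref{kbound} and (T2), $|k|\le C\epsilon_J\ell_\al^{-2}$ on $\sigma_\al P_0$. Also,
$$h(v^c)\ge\tfrac34h(V^c)-3h(f^c).$$
Combine this with \eqref{orth} and the inequality in \eqref{ideal}, recalling that $\chi_\beta=1$ near $\sigma_\beta P_0$. We obtain
$$h(v)+\tilde H\ge\tfrac14h(\varphi_\al)-C\epsilon_J\ell_\al^{-2}I\quad\hbox{on }\sigma_\al P_0 .$$
As $h(\varphi)$ is positive definite on $P_0$, (d) follows for large $J$. \qed

\section{Construction of the metric and proof of Theorem \ref{single}}

From now on $r$, $M$ and $v$ are fixed. All equations are taken in $\R^3_+$. Let $\hat v$ be the symbol in Theorem \ref{map}(b). When a color $c$ is under discussion, the discrete variables in symbols and in $T_j$ are frozen at $(\varpi_c,q_c)$.

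For $P=P_0$ or $P_1$, define the compact sets
$$\Sigma_c(P)=\ov{\bigcup_{\al\in c}v_\al(P)}\subset\{|\xi^c|\ge2a\},\qquad \Sigma(P)=\bigcup_c\Sigma_c(P).$$
Put $\Xi_c(\xi)=\xi-\hat v(Y_c(\xi),Z_c(\xi))$. By \eqref{decode}, $\Xi_c\circ v_\al=0$ on $P_2$ for $\al\in c$. Differentiating the definition gives
\begin{equation}\label{split}
d\xi=d\Xi_c+\partial_y\hat v(Y_c,Z_c)\,dY_c+\partial_z\hat v(Y_c,Z_c)\,dZ_c .
\end{equation}
The next lemma says that \eqref{poh} is the only obstruction to correcting a tame error by a change of the metric.

\begin{lemma}\label{realize}
Let $P=P_0$ or $P_1$, and let $\mathcal O$ be a neighborhood of $\Sigma(P)$. Let $(k_\al)$ and $(\cR_\al)$ be tame families of symmetric tensors and of $\R^L$-valued functions, supported in $P$. Suppose that their sums satisfy $\Div S(k)=-2\cR\cdot\nabla v$. Then there is a symmetric tensor $\gamma\in C_c^\infty(\mathcal O)$ such that
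$$v^*\gamma=k,\qquad \E(v,\gamma)=\cR,\qquad \R^3_+\cap v^{-1}(\supp\gamma)\subset\bigcup_\al\sigma_\al P .$$
It depends linearly and continuously on the two families.
\end{lemma}
\pf Choose cutoffs $\Psi_c\ge0$, compactly supported in $\mathcal O\cap\{|\xi^c|>a\}$ and equal to $1$ near $\Sigma_c(P)$. For a tame family $g$ supported in a compact set $Q\subset P$, define
$$g^{[c]}=\Psi_c\cdot\hat g(Y_c,Z_c)\in C_c^\infty(\mathcal O).$$
If $v(x)\in\supp g^{[c]}$, then Theorem \ref{map}(c) shows that $x=\sigma_\al y$ with $\al\in c$ and $y\in Q$. In that case $\Psi_c=1$ near $v(x)$. In particular,
$$g^{[c]}\circ v=\sum_{\al\in c}g_\al\circ\sigma_\al^{-1}.$$
Every tensor constructed below has a factor of the form $g^{[c]}$, which gives the assertions about supports.

\smallskip
\noindent{\it Step 1. Tangential directions.} The tensor $\gamma^1=\sum_ck^{[c]}_{il}\,dY_c^i\otimes dY_c^l$ satisfies $v^*\gamma^1=k$. Expand the contribution of a color $c$ to $\E(v,\gamma^1)$ on $\sigma_\al P$, $\al\in c$. Each term is a component of $\hat k$ or of its first derivatives, evaluated at $(y,w_\al)$, times a smooth function of the $2$-jet of $v_\al$. So $\E(v,\gamma^1)$ is the sum of a tame family supported in $P$.

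Subtracting it and using \eqref{poh}, we reduce to the case $k=0$ and $\cR\cdot\nabla v=0$. By \eqref{decode}, the matrices $\nabla v_\al$ are uniformly injective on $P$. We may therefore replace each $\cR_\al$ by its component orthogonal to the range of $\nabla v_\al$. This preserves tameness and does not change $\cR$. Thus we may assume that $\cR_\al\cdot\nabla v_\al=0$ for each $\al$.

\smallskip
\noindent{\it Step 2. Two kinds of tensors with $v^*\gamma=0$.} Let $g$ be a scalar tame family supported in $Q\subset P$. Let $\Xi$ be a smooth function with $\Xi\circ v_\al=0$ on $Q$ for all $\al\in c$. The tensor $\gamma=-\frac23\,\Xi\,g^{[c]}|dY_c|^2$ vanishes along $v$, and $|\nabla(Y_c\circ v_\al)|^2=3$ on $P$. Hence
\begin{equation}\label{typeA}
\E(v,\gamma)=\sum_{\al\in c}\sigma_{\al\#}\big(g_\al\,d\Xi(v_\al)\big).
\end{equation}
Next let $(X_\al)$ be a tame family of vector fields supported in $P$, and let $Z$ be a component of $Z_c$. Put $\gamma=X_i^{[c]}(dY_c^i\otimes dZ+dZ\otimes dY_c^i)$. Since $Z\circ v_\al$ is constant on $P_2$, we have $v^*\gamma=0$. For the same reason, the first variation at $v_\al$ in a direction $\dot v$ is $\int X_\al\cdot\nabla(dZ(\dot v))$. Hence
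\begin{equation}\label{typeB}
\E(v,\gamma)=\sum_{\al\in c}\sigma_{\al\#}\big((\Div X_\al)\,dZ(v_\al)\big).
\end{equation}
It remains to write $\cR$ as a finite sum of right hand sides of these two types.

\smallskip
\noindent{\it Step 3. Address directions.} We regard $\cR_\al$ as a covector and omit the evaluation at $v$. By \eqref{split} and Step 1, for $\al\in c$,
$$\cR_\al=\cR_\al\cdot d\Xi_c+g_\al\,dZ_c,\qquad g_\al=\cR_\al\cdot\partial_z\hat v(\cdot,w_\al).$$
The first term is of type \eqref{typeA}. For the second, we find a tame family of row vectors $\mu_\al\in\R^4$ with
$$\mu_\al=\int g_\al+r\sum_j\mu_{\al j}\,DT_j(z_\al).$$
For $\al\ne\emptyset$ it is given by a Neumann series. The series converges with all derivatives, since $2r<1$ and the compositions of the $T_j$ have uniformly bounded derivatives. The equation at the root then defines $\mu_\emptyset$.

Fix $\psi\in C_c^\infty(B)$ with $\int\psi=1$. The function
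$$g_\al-\mu_\al\psi+\sum_j\mu_{\al j}\,DT_j(z_\al)\,r^{-2}\psi\circ\sigma_j^{-1}$$
has integral zero. By Lemma \ref{bog}, its four components are divergences of tame families supported in $P$. Multiplying by $dZ_{c(\al)}$ and summing therefore gives terms of type \eqref{typeB}. What is left of $\sum_\al\sigma_{\al\#}(g_\al\,dZ_{c(\al)})$ is
$$\psi\,\mu_\emptyset\,dZ_{c(\emptyset)}+\sum_{\al,j}\sigma_{\al\#}\Big(r^{-2}(\psi\circ\sigma_j^{-1})\,\mu_{\al j}\,d\big(Z_{c(\al j)}-T_j\circ Z_{c(\al)}\big)\Big).$$
The function $Z_{c(\al j)}-T_j\circ Z_{c(\al)}$ depends only on $c(\al)$ and $j$. By \eqref{decode}, it vanishes on $v_\al(\sigma_j\ov B)=v_{\al j}(\ov B)$. Likewise, $Z_{c(\emptyset)}-z_\emptyset$ vanishes on $v(\ov B)$. So the remaining terms are of type \eqref{typeA}. All the steps are linear and continuous. \qed

Put $\mathcal O_c=\{\xi\in\R^L:|\xi^c|>\frac74a,\ Y_c(\xi)\in{\rm int}\,P_1\}$. This is an open neighborhood of $\Sigma_c(P_0)$.

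\begin{lemma}\label{metric}
There is a smooth Riemannian metric $G$ on $\R^L$ such that $G-g_0$ has compact support in $\bigcup_c\mathcal O_c$ and $v:\R^3_+\to(\R^L,G)$ is harmonic.
\end{lemma}
\pf By Theorem \ref{map}, $-\Delta v$ is the sum of a tame family supported in $B^*$, and $\Div S(\tilde H)=2\Delta v\cdot\nabla v$. Lemma \ref{realize} with $P=P_0$ gives $\gamma$ such that
$$\E(v,g_0+\gamma)=0,\qquad v^*(g_0+\gamma)=h(v)+\tilde H .$$
We must still achieve positivity. Put $\gamma^+=\sum_c\Psi_c(|dZ_c|^2+|d\Xi_c|^2)\ge0$. The functions $Z_c\circ v$ and $\Xi_c\circ v$ are locally constant on $\{|v^c|>a\}$. Hence $\E(v,\chi\gamma^+)=0$ for every smooth function $\chi$.

Let $\xi=\lim v_{\al_i}(y_i)\in\Sigma_c(P_0)$, with $\al_i\in c$ and $y_i\in P_0$. Suppose that $X\ne0$ is a null vector of $\gamma^+$ at $\xi$. By \eqref{split}, $X=\lim\nabla v_{\al_i}(y_i)\,b$, where $b=dY_c(X)\ne0$. Theorem \ref{map}(d) gives $(g_0+\gamma)(X,X)\ge c_0|b|^2>0$. By compactness, for a large constant $C$ the tensor $g_0+\gamma+C\gamma^+$ is positive definite on $\Sigma(P_0)$, and hence on a neighborhood of it in $\bigcup_c\mathcal O_c$.

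Let $0\le\chi\le1$ have compact support in this neighborhood and equal $1$ near $\Sigma(P_0)$. Then $G=g_0+\chi(\gamma+C\gamma^+)$ is a metric. By the support property in Lemma \ref{realize}, $\E(v,\chi\gamma)=\E(v,\gamma)$. Thus $\E(v,G)=0$. \qed

\noindent{\bf Proof of Theorem \ref{single}.} Take $r$ so small that $\dim K<d$. Near infinity, $v$ is odd, satisfies $\Delta v=0$ and tends to zero. Hence
\begin{equation}\label{far}
|\nabla^lv(x)|\le C_l|x|^{-2-l}\quad\hbox{for large }|x|.
\end{equation}
Together with Theorem \ref{map}(a), this gives $|\nabla v|\le C/x_3$ and
\begin{equation}\label{Lp}
\int_{\R^3_+}|\nabla v|^p\le C\sum_\al\ell_\al^{3-p}<\infty\qquad\hbox{if } p\ge2\hbox{ and }2r^{3-p}<1 .
\end{equation}
In particular $v$ has finite energy. It vanishes on $\partial\R^3_+\setminus K$.

Let $x\in K$ and let $\rho$ be small. Choose $\al$ with $x\in\sigma_\al\ov B_2$ and $3\ell_\al\le\rho<3\ell_\al/r$. Then $\sigma_\al B\subset B_\rho(x)$. On $\sigma_\al B$ we have $|v|\ge2a$ and, by \eqref{decode}, $|\nabla v|\ge C^{-1}\ell_\al^{-1}$. This proves the discontinuity and \eqref{density}.

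Finally, the image of $v$ and the support of $G-g_0$ lie in the interior of a large cube. Identifying its opposite faces gives the torus $N$. \qed

\section{Stability under harmonic perturbations}

Different copies of $v$ will need different corrections of the metric. We first separate their images by rotating them in $\C^L$.

\begin{lemma}\label{rotate}
There is a smooth metric $\tilde G$ on $\C^L$ such that $\tilde G-g_0$ has compact support in $\{|\xi|>a\}$ and, for each $\vartheta\in[0,1]$, the map $e^{i\vartheta}v$ is harmonic into $(\C^L,\tilde G)$. Moreover,
\begin{equation}\label{suppG}
\supp(\tilde G-g_0)\cap e^{i\vartheta}\R^L\subset e^{i\vartheta}\supp(G-g_0).
\end{equation}
\end{lemma}
\pf Consider the open set where the complex bilinear square $\xi\cdot\xi$ is nonzero and has an argument in $(-2,4)$. Denote this argument by $2\tau(\xi)$, and write $e^{-i\tau}\xi=\xi_1+i\xi_2$ with $\xi_1,\xi_2\in\R^L$. Define
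$$\tilde G=g_0+\kappa_1(\tau)\,\kappa_2(|\xi_2|)\,\xi_1^*(G-g_0).$$
Here $0\le\kappa_1,\kappa_2\le1$, the function $\kappa_1\in C_c^\infty((-1,2))$ equals $1$ near $[0,1]$, and $\kappa_2$ equals $1$ near $0$ and has small support. The added term has compact support in the open set. Where $\xi_2=0$ we have $|d\xi_1(X)|\le|X|$, so $\tilde G$ is positive definite there. It is thus positive definite everywhere if the support of $\kappa_2$ is small enough.

The reflection $\xi\mapsto e^{2i\vartheta}\bar\xi$ sends $(\tau,\xi_1,\xi_2)$ to $(2\vartheta-\tau,\xi_1,-\xi_2)$. It is an isometry near its fixed set $e^{i\vartheta}\R^L$. This set is therefore a totally geodesic copy of $(\R^L,G)$, and $e^{i\vartheta}v$ is harmonic. The statements about supports follow from the formula. \qed

Let $\Omega_0=\{x\in\R^3_+:|v(x)|>a/2\}$. This set is bounded, so we can fix $R_*$ with $\ov\Omega_0\subset B_{R_*/2}$.

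\begin{lemma}\label{perturb}
Given $\vartheta\in[0,1]$, $m\in\mathbb N$ and $\epsilon>0$, there exist $l\in\mathbb N$ and $\delta>0$ with the following property. Let $b\in C^\infty(\ov B_{R_*},\C^L)$ be odd, with $\Delta b=0$ in $\Omega_0$ and $\|b\|_{C^l}<\delta$. Then there is a smooth symmetric tensor $\gamma_b$ on $\C^L$, supported in the $\epsilon$-neighborhood of $e^{i\vartheta}\Sigma(P_1)$, such that
$$\|\gamma_b\|_{C^m}<\epsilon,\qquad \E(e^{i\vartheta}v+b,\tilde G+\gamma_b)=0\ \hbox{ in }\Omega_0 .$$
\end{lemma}
\pf We may assume $\epsilon<a/4$. It suffices to construct $\gamma_b$ for $b$ near $0$, with the stated support, so that $\gamma_b\to0$ in $C^\infty$ as $b\to0$ in $C^\infty$. Using a fixed radial cutoff equal to $1$ on $B_{R_*/2}$, we regard $b$ as an odd function on $\R^3$.

Put $\tilde v=e^{i\vartheta}v$. The proof of Lemma \ref{realize} used only parts (b) and (c) of Theorem \ref{map}. It therefore applies to $\tilde v$, with $(\tilde Y_c,\tilde Z_c)(\xi)=(Y_c,Z_c)({\rm Re}\,e^{-i\vartheta}\xi)$.

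We first absorb $b$ into a diffeomorphism of the target. The function
$$\hat\sigma(y,w)=(\zeta+\lambda(\varrho)\varpi y',\ \lambda(\varrho)y_3)$$
satisfies $\hat\sigma(y,w_\al)=\sigma_\al y$. Hence $\hat\sigma(\tilde Y_c,\tilde Z_c)\circ\tilde v$ is the identity on $\{|v^c|>a\}$. A partition of unity subordinate to the sets $\{|\xi^c|>a\}$ gives $X\in C_c^\infty(\C^L,\R^3)$ such that
$$X\circ\tilde v={\rm id}\quad\hbox{on }\Omega_1=\{x\in\R^3_+:\max_c|v^c(x)|>\tfrac32a\}.$$
For small $b$, the map $\Theta={\rm id}+b\circ X$ is a diffeomorphism close to the identity, and $\Theta\circ\tilde v=\tilde v+b$ on $\Omega_1$.

Choose $\rho_c\in C_c^\infty(\mathcal O_c)$ with $\sum_c\rho_c=1$ near $\supp(G-g_0)$. Consider a point of $\Omega_0$ where $\sum_c\rho_c(v)\ne1$. There $\Delta v=\Delta b=0$. By \eqref{suppG}, $\tilde v$ is at a fixed positive distance from $\supp(\tilde G-g_0)$. Hence, for small $b$,
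\begin{equation}\label{outside}
\E(\tilde v+b,\tilde G)=0\quad\hbox{on }\Omega_0\cap\Big\{\sum_c\rho_c(v)\ne1\Big\}.
\end{equation}
Take $\psi\in C_c^\infty({\rm int}\,P_1)$ equal to $1$ on each $Y_c(\supp\rho_c)$, and put
$$\cR_\al=\psi\,\rho_{c(\al)}(v_\al)\,D\Theta(\tilde v_\al)^T\big(\E(\tilde v_\al+b\circ\sigma_\al,\tilde G)-\E(\tilde v_\al,\tilde G)\big).$$
The subtracted term is zero for each $\al$, but we keep it in the symbol. For $b\circ\sigma_\al$ we use the symbol $b\circ\hat\sigma$, which vanishes for $\varrho=0$ because $b$ is odd. Thus $(\cR_\al)$ is tame and supported in $P_1$. Its symbol vanishes for $\varrho=0$ and tends to zero with $b$. By Theorem \ref{map}(c) and \eqref{outside}, its sum satisfies
$$\cR=D\Theta(\tilde v)^T\E(\tilde v+b,\tilde G)=\E(\tilde v,\Theta^*\tilde G)\quad\hbox{in }\Omega_1 .$$

Set $F_\al=2\cR_\al\cdot\nabla\tilde v_\al$. The symbol of $R_\al\int F_\al$ vanishes for $\varrho=0$, so Lemma \ref{flux} solves \eqref{kirch}. Lemma \ref{balance} gives a tame family supported in $P_1$ whose sum solves $\Div S(k)=2\cR\cdot\nabla\tilde v$. Lemma \ref{realize} then gives $\gamma$ with $\E(\tilde v,\gamma)=-\cR$, supported in the $\epsilon/2$-neighborhood of $e^{i\vartheta}\Sigma(P_1)$. By the continuity statements in these lemmas, $\gamma\to0$ as $b\to0$.

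Put $\gamma_b=(\Theta^{-1})^*\gamma$. In $\Omega_1$ we have $\E(\tilde v,\Theta^*(\tilde G+\gamma_b))=0$, which is the required equation there. On $\Omega_0\setminus\Omega_1$, every $\rho_c(v)$ vanishes and $\tilde v+b$ avoids $\supp\gamma_b$. So the equation follows there from \eqref{outside}. \qed

\section{Proof of Theorem \ref{main}}

Choose $r$ so small that Theorem \ref{map} applies and $2r^{3-p}<1$. Fix $0<\mu\le a/20$ with $\tilde G\ge2\mu g_0$, and put
$$\vartheta_k=2^{-k},\qquad \epsilon_k=2^{-k}\mu\qquad(k\ge1).$$
Let $l_k$ and $\delta_k$ be given by Lemma \ref{perturb} for $(\vartheta,m,\epsilon)=(\vartheta_k,k,\epsilon_k)$. Write $\langle f\rangle=|f|+|x_3||\nabla f|$.

\smallskip
\noindent{\it Step 1. Choice of the copies.} We choose inductively points $x_k\in O$, balls $D_k=B_{R_k}(x_k)$ with $R_k\le2^{-k}$, and maps
$$u_k(x)=e^{i\vartheta_k}v\big((x-x_k)/\rho_k\big),$$
which are smooth outside $K_k=x_k+\rho_kK$. Take $x_k$ in the $k$-th member of a countable base of nonempty open subsets of $O$, and outside the nowhere dense compact set $\bigcup_{j<k}K_j$. The earlier maps are smooth near $x_k$ and vanish at $x_k$. So we can choose $R_k$ such that $\ov D_k$ avoids $\bigcup_{j<k}K_j$ and
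\begin{equation}\label{old}
\sum_{j<k}\langle u_j\rangle\le\epsilon_k\quad\hbox{in }D_k .
\end{equation}
Let $\psi_k\in C_c^\infty(D_k)$ be radial about $x_k$ and equal to $1$ on $B_{R_k/2}(x_k)$. By \eqref{far} and \eqref{Lp}, we can take $\rho_k<R_k/(2R_*)$ so small that
\begin{align}
&\langle u_k\rangle\le\epsilon_k\ \hbox{ outside }D_k,\label{new}\\
&\|\nabla u_k\|_{L^2}+\|\nabla u_k\|_{L^p}+\|(1-\psi_k)u_k\|_{C^k(\R^3)}\le2^{-k},\label{sum}\\
&\Big\|\sum_{j<k}u_j(x_k+\rho_k\,\cdot)\Big\|_{C^{l_k}(\ov B_{R_*})}<\delta_k/2,\label{past}\\
&\big\|\big((1-\psi_k)u_k\big)(x_j+\rho_j\,\cdot)\big\|_{C^{l_j}(\ov B_{R_*})}\le2^{-k}\delta_j\qquad(j<k).\label{future}
\end{align}

Set $u=\sum_ku_k$. A compact subset of $\ov{\R^3_+}\setminus\ov O$ meets only finitely many $D_k$. By \eqref{sum}, the series converges smoothly on it. If $k$ is the largest index with $x\in D_k$, then \eqref{old} and \eqref{new} give
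\begin{equation}\label{one}
\sum_{j\ne k}\langle u_j\rangle(x)\le2\epsilon_k .
\end{equation}
If $x$ lies in no $D_k$, then $\sum_j\langle u_j\rangle(x)\le\mu$. Hence $\sum_j\langle u_j\rangle$ is bounded in $\R^3_+$. By \eqref{sum}, $\nabla u\in L^2\cap L^p$, and the series converges in $H^1$ on each half ball. Thus $u$ has trace zero, and (i) holds.

\smallskip
\noindent{\it Step 2. The equation.} Let $\Omega^k=x_k+\rho_k\Omega_0$, which is the set where $|u_k|>a/2$. By \eqref{old} and \eqref{new}, it lies in $D_k$ and meets no $D_j$ with $j>k$. So \eqref{one} holds on $\Omega^k$. In particular $\Delta u_j=0$ there for $j\ne k$, since $\Delta v=0$ wherever $|v|<2a$. On $\Omega^k$ we have $u=u_k+b_k$, where
$$b_k=\sum_{j<k}u_j+\sum_{j>k}(1-\psi_j)u_j$$
is smooth and odd on $D_k$. By \eqref{past} and \eqref{future}, Lemma \ref{perturb} applies to $b_k(x_k+\rho_k\,\cdot)$. It gives a tensor $\gamma_k$ with
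$$\|\gamma_k\|_{C^k}<\epsilon_k,\qquad \E(u,\tilde G+\gamma_k)=0\ \hbox{ in }\Omega^k.$$
Therefore
$$G_\infty=\tilde G+\sum_k\gamma_k$$
is a smooth metric on $\C^L$, and it is Euclidean outside a compact set.

The set $u(\Omega^k)$ lies within distance $2\epsilon_k$ of $e^{i\vartheta_k}\R^L$. For $j\ne k$, the distance from this subspace to $e^{i\vartheta_j}\Sigma(P_1)$ is at least
$$2a\sin|\vartheta_j-\vartheta_k|\ge\tfrac a2\,2^{-\min(j,k)}>2\epsilon_k+\epsilon_j .$$
So $u(\Omega^k)$ avoids $\supp\gamma_j$, and $\E(u,G_\infty)=0$ in $\Omega^k$.

At a point of $\R^3_+$ outside all the $\Omega^k$, every $\Delta u_j$ vanishes and $|u|\le a/2+\mu<a$. Since $G_\infty=g_0$ on $\{|\xi|<a\}$, the equation holds there too. Thus $u$ is harmonic in $\R^3_+$. We pass to a torus as in the proof of Theorem \ref{single}.

\smallskip
\noindent{\it Step 3. The singularities.} Every neighborhood of a point of $\ov O$ contains some $D_k$. It therefore contains points of $\R^3_+$ where $|u|\ge2a-2\epsilon_k>a$. Since the trace is zero, it also contains points of $\R^3_+$ where $|u|<a/2$. This proves (ii).

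The lower bound \eqref{density} was obtained on the balls $\sigma_\al B\subset\Omega_0$, and $b_k$ is smooth near $K_k$. Hence there is $c_1>0$, independent of $k$, such that
$$\liminf_{\rho\to0}\ \rho^{-1}\int_{B_\rho(x)\cap\R^3_+}|\nabla u|^2\ge c_1\qquad(x\in K_k).$$
Suppose that \eqref{mono} holds on a nonempty open set $O'\subset O$. Since $|\nabla u|^2\in L^1$, the quantity $R^{-1}\int_{B_R(x_*)\cap\R^3_+}|\nabla u|^2$ tends to zero with $R$ for all $x_*$ outside a set of zero length; see \cite[\S2.4.3]{EG}. Fix such a point $x_*\in O'$. Each $B_R(x_*)$ contains a point of $O'\cap\bigcup_kK_k$. Applying \eqref{mono} at that point gives
$$c_1\le CR^{-1}\int_{B_{2R}(x_*)\cap\R^3_+}|\nabla u|^2+CR .$$
This is false for small $R$, which proves (iii). \qed

\noindent{\bf Proof of Corollary \ref{cor}.} For the first assertion, take $O=\partial\R^3_+$ and restrict $x\mapsto u(x_1,x_2,x_n)$ to $B_1^+\subset\R^n$. For the second, let $O$ be a disk. Restrict $u$ to a smooth bounded convex domain in $\R^3_+$ whose boundary contains a neighborhood of $\ov O$ in the plane. Its trace is smooth away from $\ov O$ and constant near $\ov O$. Both maps have finite energy and are smooth and harmonic in the interior, so both are stationary. \qed

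\end{document}
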